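# Hyperbolic manifolds have negative jet curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Demailly's conjecture that a compact directed manifold is Kobayashi hyperbolic if and only if it carries a nondegenerate $k$-jet metric of negative jet curvature for large $k$. We determine the optimal curvature bound for every compact directed manifold, hyperbolic or not. We also prove the conjecture of Dinh, Nguyen and Vu that a compact Kähler manifold is hyperbolic if and only if its geometric hyperbolic index is positive.

## 1. Introduction

Let $(X,V)$ be a compact directed manifold: $X$ is a compact complex manifold and $V\subset T_X$ is a holomorphic subbundle of positive rank. The main case is $V=T_X$. All curves below are tangent to $V$. Fix a Hermitian metric $\omega$. By Brody's lemma, Kobayashi hyperbolicity is equivalent to the absence of nonconstant entire curves, and to a uniform bound on $|f'(0)|$ for discs $f:\mathbb D\to X$.

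Let $(X_k,V_k)$ be the Demailly–Semple tower. A *$k$-jet metric* is a singular metric $h$ on $\mathcal O_{X_k}(-1)$ whose dual has quasi-plurisubharmonic weights. Write $\Theta_h$ for the curvature current of the dual. The metric has *negative jet curvature* if $\Theta_h$ dominates a Hermitian metric along $V_k$. It is *nondegenerate* if its weights are locally bounded on the set $X_k^{\rm reg}$ of regular jets. We call it *admissible* if they are smooth there.

### Previous results

Demailly proved that a nondegenerate metric of negative jet curvature forces hyperbolicity [D, Theorem 7.8], and conjectured the converse [D, Conjecture 7.13]. He also showed that no fixed $k$ suffices, even for surfaces [D, Theorem 8.2]. When $V$ has rank one, the tower is trivial and the converse follows from Candel's uniformization theorem [C]. To my knowledge it was open for $V=T_X$ in every dimension at least two.

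Recent preprints show that compact hyperbolic manifolds have ample canonical bundle ([O] in the Kähler case, [QT] in general). That property does not characterize hyperbolicity, and we do not use it.

For Kähler $(X,\omega)$, Dinh, Nguyen and Vu [DNV] introduced the index
$$\operatorname{hyp}^{(k)}(X,\omega)=\inf_T\ \{T\}\cdot c_1(\mathcal O_{X_k}(1)).$$
Here $T$ runs over the positive closed currents of bidimension $(1,1)$ on $X_k$ that are directed by $V_k$, have no mass outside $X_k^{\rm reg}$, and satisfy $\langle T,\omega\rangle=1$. Using $dd^c$-closed currents gives $\operatorname{hyp}_*^{(k)}$. The superscript $\infty$ denotes the supremum over $k$.

They proved that nondegenerate negative jet curvature implies $\operatorname{hyp}^{(\infty)}>0$. For $X\subset\mathbb P^n$ with the Fubini–Study metric, they proved that $\operatorname{hyp}^{(k)}>2(3^{k-1}-1)$ implies hyperbolicity. They conjectured that hyperbolicity is equivalent to $\operatorname{hyp}^{(\infty)}>0$ [DNV, Conjecture 9.12], leaving both implications open.

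### New results

**Theorem A.** *A compact directed manifold is Kobayashi hyperbolic if and only if, for all large $k$, it carries a nondegenerate $k$-jet metric of negative jet curvature. The metric can be chosen admissible.*

Let $J=J(X,V,\omega)$ be the supremum of the numbers $c$ such that some admissible metric, of some order $k$, satisfies $\Theta_h\ge c\,\omega$ along $V_k$. Put $T_f(r)=\int\log^+(r/|\zeta|)\,f^*\omega$.

**Theorem B.**

1. *If $(X,V)$ contains a rational curve, then $J=-2/a_{\min}$, where $a_{\min}>0$ is the infimum of the areas of its rational curves.*
2. *If it contains a nonconstant entire curve but no rational curve, then $J=0$.*
3. *If it is hyperbolic, then $J=1/E\in(0,\infty]$, where the following limit exists and is finite:*
$$E=\lim_{r\to1}E(r),\qquad E(r)=\sup_{f:\mathbb D\to X}\frac{T_f(r)}{-\log(1-r^2)}.$$

**Theorem C.** *Let $(X,\omega)$ be compact Kähler and $V=T_X$. Then $\operatorname{hyp}^{(\infty)}\ge\operatorname{hyp}_*^{(\infty)}=J$, with equality throughout if $X$ is not hyperbolic. In particular, $X$ is hyperbolic if and only if $\operatorname{hyp}^{(\infty)}>0$, and contains a rational curve if and only if $\operatorname{hyp}^{(\infty)}<0$.*

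Thus every smooth hyperbolic hypersurface, including those of sharp degree in [GHX], has a negatively curved jet metric and positive index. The proof gives no effective value of $k$.

### Method

Hahn–Banach duality produces a harmonic measure on the space of formal curves (§3). An estimate uniform in the jet order shows that almost all of these curves converge (§4). Wronskians show that metrics built from jet differentials detect the full canonical degree of the measure, although they degenerate at singular jets (§5). A Gauss–Bonnet inequality bounds that degree from below (§6).

The duality follows Sullivan [S]. Harmonic measures and Gauss–Bonnet formulas for laminations are developed in [Ga, Gh, C]. The idea that bounded Euler characteristic forces laminarity appears in [Du, dT]. Wronskians were used as invariant jet differentials in [D, B].

## 2. Calculus on jets

We omit pullback signs and put $dd^c=\frac i\pi\partial\bar\partial$. For a $(1,1)$-form $\alpha$, write $f^*\alpha=\alpha(f')\frac i\pi d\zeta\wedge d\bar\zeta$, and put $|f'|^2=\omega(f')$. The Poincaré metric $\lambda=(1-|\zeta|^2)^{-1}$ satisfies $(\log\lambda)_{\zeta\bar\zeta}=\lambda^2$.

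We use these facts from [D, §§5–6], which are trivial in rank one.

* A nonconstant curve $f$ has lifts $f_{[k]}$ to $X_k$, and $f'_{[k-1]}$ takes values in $\mathcal O_{X_k}(-1)$.
* $X_k^{\rm reg}$ is the space of $k$-jets of immersed curves modulo reparametrization. Its complement is the zero set of the morphism $\mathcal O_{X_k}(-1)\to\mathcal O_{X_1}(-1)$ sending $f'_{[k-1]}$ to $f'$.
* The direct image of $\mathcal O_{X_k}(m)$ on $X$ is the vector bundle $E_{k,m}$ of invariant jet differentials of order $\le k$ and weight $m$. These are the polynomial differential operators satisfying $P(f\circ\phi)=(\phi')^m\,P(f)\circ\phi$.

Let $\Omega=\varprojlim X_k^{\rm reg}$, the space of smooth formal germs of curves. Functions on $X_k^{\rm reg}$ are also regarded as functions on $\Omega$. For smooth $u$ on $X_k^{\rm reg}$, define on $X_{k+1}^{\rm reg}$
$$\partial u=\frac{(u\circ f_{[k]})_\zeta}{|f'|},\qquad \Delta u=\frac{(u\circ f_{[k]})_{\zeta\bar\zeta}}{|f'|^2}.$$
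The first expression is defined up to a unimodular factor common to all $u$. The usual product and chain rules hold. A *test function* is an element of some $C_c^\infty(X_k^{\rm reg})$.

An admissible $k$-jet metric gives a conformal metric $h(f)=|f'_{[k-1]}|_h$ on each curve. Put
$$\kappa_h=\frac{(\log h(f))_{\zeta\bar\zeta}}{|f'|^2}=\frac{\Theta_h(f'_{[k]})}{|f'|^2}.$$
An admissible metric is also admissible of every higher order. Weighted geometric means of admissible metrics are admissible.

The directions $f'_{[k]}$ of immersed curves are dense in $V_k$ over $X_k^{\rm reg}$. Moreover, the part of $\Theta_h$ carried by the complement of $X_k^{\rm reg}$ is positive. So lower bounds for $\Theta_h$ along $V_k$ can be checked on $\kappa_h$, and
$$J=\sup_h\inf_\Omega\kappa_h.$$

We need three families of admissible metrics.

**The metrics $n_k$.** Let $\omega_0=\omega$. Inductively, let $\Theta_k$ be the curvature of $\mathcal O_{X_k}(1)$ induced by $\omega_{k-1}$. Choose a positive integer $C_k$ such that $\omega_k=C_k\omega_{k-1}+\Theta_k>0$. Put
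$$n_k=|f'_{[k]}|_{\omega_k},\qquad q_k=n_k^2/n_0^2.$$
Then $n_k\le Cn_{k+1}$ and $\kappa_{n_k}=O(q_{k+1})$. The function $\log q_{k-1}$ is an exhaustion of $X_k^{\rm reg}$, and $\Delta\log q_{k-1}=O(q_k)$.

**The metrics $H_k$.** Expand $\omega_k=a_0\omega+\sum_{j=1}^ka_j\Theta_j$. Put $a=\sum_{j\ge1}a_j$ and $H_k=\prod_{j\ge1} n_{j-1}^{a_j/a}$. Then
$$\kappa_{H_k}=(q_k-a_0)/a.\tag{2.1}$$
Since $H_1=n_0$, the function $\kappa_{n_0}$ is bounded below. Hence $J>-\infty$.

**The metrics $h_{k,m}$.** Choose a smooth Hermitian metric on $E_{k,m}$, and let $h_{k,m}(f)^m$ be the norm of the functional $P\mapsto P(f)$. This functional is a holomorphic section of $E_{k,m}^*\otimes\mathcal O_{X_k}(m)$, and $E_{k,m}$ comes from $X$. Thus $\Theta_{h_{k,m}}\ge-C\omega$. With constants depending on $k,m$,
$$\kappa_{h_{k,m}}\ge-C,\qquad C^{-1}n_0\le h_{k,m}\le Cn_{k-1}.\tag{2.2}$$
If $P$ has order $\le k$ and weight $p$ dividing $m$, then $|P|^{1/p}\le Ch_{k,m}$ locally over $X$.

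Finally, suppose that $h$ is admissible of order $k$ and $\kappa_h\ge c+\varepsilon q_k$, with $\varepsilon>0$. We have $h\le Cn_k$, so $\log h(f)$ is bounded above near the zeros of $f'$. Therefore, for some $\varepsilon'>0$, every nonconstant curve satisfies
$$(\log h(f))_{\zeta\bar\zeta}\ge c|f'|^2+\varepsilon'h(f)^2\tag{2.3}$$
in the sense of distributions. We will combine this with the Ahlfors–Schwarz lemma: if $\log\rho$ is subharmonic on $\mathbb D$ and $(\log\rho)_{\zeta\bar\zeta}\ge\varepsilon\rho^2$, then $\rho\le\varepsilon^{-1/2}\lambda$.

## 3. Harmonic measures

A *harmonic measure* is a Borel probability measure $\mu$ on $\Omega$ such that every $q_k$ is integrable and $\int\Delta u\,d\mu=0$ for all test functions $u$. Write $\Phi(u)=\int\Delta u\,d\mu$ whenever this is defined.

**Lemma 3.1.** *Let $u$ be smooth and bounded below on $X_k^{\rm reg}$, with $\Delta u\le g\in L^1(\mu)$. Then $\Delta u\in L^1(\mu)$ and $\Phi(u)\ge0$.*

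*Proof.* Put $t=\log q_{k-1}$. Choose a smooth concave $\beta$ with $\beta'=1$ on $(-\infty,0]$ and $\beta'=0$ on $[1,\infty)$. The function $\beta(u+\varepsilon t-T)$ is constant outside a compact set, so its Laplacian has integral zero. By concavity,
$$\int\beta'(u+\varepsilon t-T)(g-\Delta u)\,d\mu\le\int\beta'(u+\varepsilon t-T)(g+\varepsilon\Delta t)\,d\mu.$$
Let $T\to\infty$, using monotone convergence on the left, and then let $\varepsilon\to0$. ∎

Define
$$K_l=\int\kappa_{n_l}\,d\mu,\qquad K_\infty=\sup_lK_l,\qquad K^\sharp=\sup_{k,m}\int\kappa_{h_{k,m}}\,d\mu.$$
By Lemma 3.1 and (2.2), the sequence $K_l$ is nondecreasing, each $\kappa_{h_{k,m}}$ is integrable, and $K^\sharp\le K_\infty$.

Let $\mathcal E$ be the space of real functions that are continuous on some $X_j^{\rm reg}$ and are $O(q_k)$ for some $k$. Fix a smooth cutoff $0\le\theta\le1$, equal to $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$.

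**Lemma 3.2.** *Let $\Lambda$ be a positive linear functional on $\mathcal E$ with $\Lambda(1)=1$ and $\Lambda(\Delta u)=0$ for all test functions. Suppose that $\Lambda(\varphi)\le c$ whenever $\varphi\le\kappa_{h_{k,m}}$ for some $k,m$. Then $\Lambda$ agrees on bounded functions with a harmonic measure satisfying $K^\sharp\le c$.*

*Proof.* The function $q_{k-1}$ is an exhaustion of $X_k^{\rm reg}$ and $\Lambda(q_{k-1})<\infty$. So on bounded continuous functions on $X_k^{\rm reg}$, the functional $\Lambda$ is represented by a probability measure. These measures are compatible and define a measure $\mu$ on $\Omega$. Truncation gives $\int q_k\,d\mu\le\Lambda(q_k)$ and $\int\kappa_{h_{k,m}}d\mu\le c$.

It remains to prove harmonicity, since $\Delta u$ need not be bounded. Let $u\in C_c^\infty(X_j^{\rm reg})$, $t=\log q_j$ and $\theta_T=\theta(t/T)$. Choose a smooth concave $\beta$, eventually constant, with $0\le\beta'\le1$ and $\beta''<0$ on $[1,2]$. From $\Lambda(\Delta\beta(t/T))=0$ we get
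$$\Lambda\big(-\beta''(t/T)|\partial t|^2\big)\le CT.$$
Hence $\Lambda(|\partial\theta_T|^2+|\Delta\theta_T|)\le C/T$. Expanding $\Lambda(\Delta(u\theta_T))=0$ and using Cauchy–Schwarz gives $\Lambda(\theta_T\Delta u)\to0$. The function $\theta_T\Delta u$ is bounded, so this limit equals $\int\Delta u\,d\mu$. ∎

**Proposition 3.3.** *If $J<\infty$, there is a harmonic measure with $K^\sharp\le J$.*

*Proof.* For $\varphi\in\mathcal E$ set
$$p(\varphi)=\inf\{b+sJ:\ b\in\mathbb R,\ s>0,\ h\text{ admissible},\ \varphi\le b+s\kappa_h\}.$$
We have $p<\infty$ by (2.1), and $p(0)\ge0$ by the definition of $J$. Taking geometric means of metrics shows that $p$ is subadditive. It is therefore finite and sublinear.

Using $h=n_0$ and $s\to0$ gives $p(\varphi)\le\sup\varphi$. Using $h=n_0e^{\pm u/s}$ gives $p(\pm\Delta u)\le0$ for test functions $u$. Also $p(\varphi)\le J$ if $\varphi\le\kappa_h$. By Hahn–Banach there is a linear functional $\Lambda\le p$, and it satisfies the hypotheses of Lemma 3.2 with $c=J$. ∎

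## 4. The radius of convergence

**Lemma 4.1.** *There are smooth exhaustions $\Psi_k\ge0$ of $X_k^{\rm reg}$, $k\ge2$, nondecreasing in $k$, and a constant $C$ independent of $k$, with the following properties. Put $\Psi_\infty=\sup_k\Psi_k$.*

(a) *$\Delta\Psi_k\ge-Cq_1$ and $\Delta\Psi_k+2|\partial\Psi_k|^2\ge C^{-1}e^{2\Psi_k}-Cq_1$.*

(b) *If $(2k)!$ divides $m$, then $\Psi_k\le3\log(h_{k,m}/n_0)+C_{k,m}$.*

(c) *$\Psi_\infty(\gamma)<\infty$ if and only if $\gamma$ converges. In that case $\gamma$ is the germ at $0$ of a curve $f$, holomorphic near $\overline{\mathbb D}$, with $C^{-1}e^{-\Psi_\infty(\gamma)}\le|f'|\le C$.*

*Proof.* **Local construction.** Take coordinates $z$ on $X$ such that $dz_1,\dots,dz_r$ is a frame of $V^*$, and put $x=z_1$. Then $\xi=(z,dz_2/dx,\dots,dz_r/dx)$ is a coordinate system on an open subset of $X_1$. Cover $X_1$ by finitely many such charts $(U_\alpha,\xi_\alpha,x_\alpha)$. Choose $\chi_\alpha\in C_c^\infty(U_\alpha)$ with $\sum\chi_\alpha^2=1$. All estimates in $U_\alpha$ are made on a fixed compact neighbourhood of $\operatorname{supp}\chi_\alpha$, where $|x_\alpha'|\asymp n_0$.

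Along a germ, expand $\xi=\sum a_js^j$ with $s=x-x(0)$. Define a smooth function $\tau=\tau_{\alpha,k}$ on regular $k$-jets by
$$\sum_{j=1}^{k-1}|a_j|^2e^{-2j\tau}=1.\tag{4.1}$$
Since $|a_1|\ge1$, we have $\tau\ge0$. Moreover $\tau$ is nondecreasing in $k$, and
$$\max_{1\le j<k}|a_j|^{1/j}\le e^\tau\le2\max_{1\le j<k}|a_j|^{1/j}.\tag{4.2}$$

We have $da_j/dx=(j+1)a_{j+1}$. For $1\le j<k$ put
$$A_j=a_je^{-j\tau},\qquad B_j=(j+1)a_{j+1}e^{-j\tau},\qquad S^2=\sum j^2|A_j|^2\ge1.$$
Applying $\partial_x\partial_{\bar x}$ to (4.1) gives
$$2\tau_{x\bar x}\sum j|A_j|^2=\sum|B_j-2j\tau_xA_j|^2.$$
Thus $\tau_{x\bar x}\ge0$ and $\|B\|\le S(\sqrt{2\tau_{x\bar x}}+2|\tau_x|)$. Shifting the index gives $\|B\|^2\ge e^{2\tau}S^2-|a_1|^2$. Therefore
$$e^{2\tau}\le4\tau_{x\bar x}+8|\tau_x|^2+|a_1|^2,\qquad |a_1|^2\le Cq_1.\tag{4.3}$$

**Change of chart.** We claim that $|\tau_{\alpha,k}-\tau_{\beta,k}|\le C$ on overlaps, uniformly in $k$.

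Regard $G(s)=\sum_{j<k}a_js^j$ as a map into the chart $U_\alpha$. By (4.2), $|G(s)-G(0)|\le2e^{\tau_\alpha}|s|$ when $e^{\tau_\alpha}|s|\le1/2$. For a small uniform $c>0$, the image of $|s|<ce^{-\tau_\alpha}$ therefore stays in a fixed compact subset of $U_\alpha\cap U_\beta$.

On $U_\alpha\cap U_\beta$, the ratio $dx_\beta/dx_\alpha$ is a nowhere zero holomorphic function. After decreasing $c$, the map
$$\phi(s)=\int_0^s\frac{dx_\beta}{dx_\alpha}(G(s'))\,ds'$$
is univalent, and its image contains the disc of radius $c'e^{-\tau_\alpha}$ about $0$. The map $\xi_\beta\circ G\circ\phi^{-1}$ is uniformly bounded on that disc. Its Taylor coefficients of order $<k$ are those of the germ in the chart $\beta$. Cauchy's inequalities and (4.2) prove the claim.

**Gluing.** Set
$$\Psi_k=\tfrac12\log\sum_\alpha\chi_\alpha^2e^{2\tau_{\alpha,k}}.$$
Then $|\Psi_k-\tau_{\alpha,k}|\le C$, so $\Psi_k$ is an exhaustion. Put $\psi_\alpha=\tau_\alpha+\log|\chi_\alpha|$ and $p_\alpha=e^{2\psi_\alpha-2\Psi_k}$. Summing over the indices with $\chi_\alpha\ne0$, we have $\sum p_\alpha=1$ and
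$$\Delta\Psi_k\ge\sum p_\alpha\Delta\psi_\alpha,\qquad \Delta\Psi_k+2|\partial\Psi_k|^2\ge\sum p_\alpha(\Delta\psi_\alpha+2|\partial\psi_\alpha|^2).$$
Since $p_\alpha\le C\chi_\alpha^2$, the derivatives of $\log|\chi_\alpha|$ contribute an error of at most $Cq_1$. Now (a) follows from $\tau_{x\bar x}\ge0$ and (4.3).

The components of $(x')^{2j+1}a_j$ are invariant jet differentials of weight $2j+1\le3j$. Hence $|a_j|\le C_{k,m}(h_{k,m}/n_0)^{3j}$, which gives (b).

Finally, (c) follows from (4.2), by restricting the series to $|s|\le ce^{-\Psi_\infty}$. Its sum is tangent to $V$ by the identity theorem. ∎

The same coordinates show that an invariant jet differential $R$ of order $\le k$ and weight $p$ satisfies, locally over $X$,
$$|R|\le Cn_0^{p}e^{p\Psi_k}.\tag{4.4}$$

Let $\Omega^{\rm an}=\{\Psi_\infty<\infty\}$. It is the union of the compact sets $G_R=\{\Psi_\infty\le R\}$.

**Corollary 4.2.** *Let $\mu$ be harmonic with $K^\sharp<\infty$. Then $\Delta\Psi_k$, $|\partial\Psi_k|$ and $e^{\Psi_\infty}$ are integrable, and*
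$$\Phi(\Psi_k)\le B:=3(K^\sharp-K_0).$$
*In particular $\mu(\Omega^{\rm an})=1$.*

*Proof.* Apply Lemma 3.1 to $3\log(h_{k,m}/n_0)-\Psi_k$. This gives the bound on $\Phi(\Psi_k)$ and, by (a), a uniform bound on $\int|\Delta\Psi_k|\,d\mu$. Applying it to $1-e^{-\Psi_k}$ gives
$$\int e^{-\Psi_k}|\partial\Psi_k|^2d\mu\le\int|\Delta\Psi_k|\,d\mu.$$
Multiply the second inequality in (a) by $e^{-\Psi_k}$ and integrate. We get $\int e^{\Psi_k}d\mu\le C$, uniformly in $k$. Finally, $|\partial\Psi_k|\le e^{\Psi_k}+e^{-\Psi_k}|\partial\Psi_k|^2$. ∎

## 5. Wronskians detect the full degree

**Proposition 5.1.** *Every harmonic measure satisfies $K_\infty=K^\sharp$.*

*Proof.* We may assume $K^\sharp<\infty$. Fix $l\ge1$ and $0<\eta<1$. We show that $K_l\le K^\sharp+2\eta B$.

**Step 1: choice of jet differentials.** With the integers $a_j$ used to define $H_l$, the bundle $\bigotimes_{j=1}^l\mathcal O_{X_j}(a_j)$ is relatively ample over $X$. Hence $X$ has a finite cover by open sets $U\Subset U'$, with $U'$ a coordinate chart, as follows. Over $U'$, invariant jet differentials $P_0,\dots,P_s$ of a common weight $p$ embed $X_l|_{U'}$ in $U'\times\mathbb P^s$. Over $U$ they satisfy $\max|P_i|\asymp H_l^p\ge C^{-1}n_0^p$.

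At any germ over $U$, we can therefore choose a coordinate $x$ and elements $P,Q$ among the $P_i$ such that, with $w=P/Q$,
$$|x'|\asymp n_0,\qquad |Q|\ge C^{-1}n_0^p,\qquad |w|\le1,\qquad n_l/n_0\le C(1+|dw/dx|).\tag{5.1}$$
Only finitely many triples $(x,P,Q)$ occur. For each, write
$$w_j=\frac{d^jw}{dx^j}=\frac{R_j}{Q^{j+1}(x')^{2j-1}}.$$
Each $R_j$ is an invariant jet differential, and $R_2$ has weight $A_0=3p+3$.

Fix an integer $d_0\ge4A_0/\eta$. Choose $N$ so large that
$$\frac{(N-1)(d-1)}{Nd-1+2(d-1)p}\ge1-\frac1d-\frac\eta{4A_0}\qquad(2\le d\le d_0).\tag{5.2}$$
For such $d$, put $M=Nd$ and
$$W_d=Q^{(d-1)M}(x')^{\binom M2}\operatorname{Wr}_x\big(x^iw^j:\ 0\le i<N,\ 0\le j<d\big).$$
This is the Wronskian, with respect to $\zeta$, of the $x^iP^jQ^{d-1-j}$. It is thus polynomial in the derivatives of the curve, and is an invariant jet differential of weight $m_d=\binom M2+(d-1)Mp$.

Choose $k\ge l+Nd_0$, and $m$ divisible by all the $m_d$. Set
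$$h=h_{k,m},\qquad t=1+\Psi_k,\qquad v=\log(n_l/h).$$
Then $|v|\le Ct$, by (4.4) and (5.1), and $\Delta v$ is integrable. It suffices to prove $\Phi(v)\le2\eta B$. Suppose that this fails.

**Step 2: an integrated l'Hôpital rule.** Let $u$ be smooth on $X_k^{\rm reg}|_{U'}$. Suppose that, locally over $U'$, we have $|u|\le Ct$ and $\Delta u\ge-g$ with $0\le g\in L^1(\mu)$. We claim that
$$\int_{\Omega|_U}t\,|\partial(u/t)|^2\,d\mu<\infty.\tag{5.3}$$

With $y=u/t$, every smooth function $\Gamma$ satisfies
$$\Delta(t\Gamma(y))=\Gamma'\Delta u+(\Gamma-y\Gamma')\Delta t+t\Gamma''|\partial y|^2.\tag{5.4}$$
Adding a multiple of $t$ to $u$, assume $0\le y\le C$. Choose $\chi\in C_c^\infty(U')$ equal to $1$ on $U$. Since $\chi$ is a function on $X$, both $\partial\chi$ and $\Delta\chi$ are bounded. By (5.4) and Young's inequality,
$$\Delta(\chi^2ty^2)\ge\chi^2t|\partial y|^2-C(g+|\Delta t|+|\partial t|+t).$$
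The error term is integrable by Corollary 4.2. Lemma 3.1, applied to $C't-\chi^2ty^2\ge0$, shows that the left side is integrable. This proves (5.3).

**Step 3: a sequence of germs.** Let $\sigma=t^{-1}|\partial t|^2\mu$. We claim that
$$\sigma\{v\ge\eta t\}=\infty.\tag{5.5}$$
Suppose not. Choose a smooth $\Gamma$ that vanishes on $(-\infty,\eta]$ and satisfies $\Gamma(y)\ge y-2\eta$. Put $u=t\Gamma(v/t)$. By (5.3) for $v$, and (5.4), $\Delta u$ is integrable. Expanding $\Phi(\theta(t/T)u)=0$ gives
$$\Big|\int\theta(t/T)\Delta u\,d\mu\Big|\le C\int_{t\ge T}\Big(\mathbf 1_{v\ge\eta t}\frac{|\partial t|^2}t+t|\partial(v/t)|^2+|\Delta t|\Big)d\mu\longrightarrow0.$$
So $\Phi(u)=0$. Since $u+2\eta t-v\ge0$, Lemma 3.1 gives $\Phi(v)\le2\eta B$, contrary to our assumption. This proves (5.5).

Consider the finite list of differentials
$$x',\quad Q,\quad P+2Q,\quad R_j\ (j\le Nd_0),\quad W_d\ (2\le d\le d_0).$$
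For $R$ in the list, put $\|R\|=|R|/n_0^{\operatorname{wt}R}$. For $A\in\mathbb N$, Step 2 applies to
$$u_{R,A}=\tfrac12\log(1+\|R\|^2e^{2At}),$$
because of (4.4) and the bound $\Delta u_{R,A}\ge-(\operatorname{wt}R)|\kappa_{n_0}|-A|\Delta t|$. Estimate (5.3) says that
$$\frac{\partial u_{R,A}}{\partial t}-\frac{u_{R,A}}t\tag{5.6}$$
lies in $L^2(\sigma)$ over $U$. The first term denotes the quotient of the two derivatives along the germ.

Each set $\{t\le T\}$ has finite $\sigma$-measure. By (5.5), we can therefore choose a sequence of germs along which $\partial t\ne0$, $t\to\infty$, $v\ge\eta t$, and each of the countably many quantities (5.6) tends to zero.

Pass to a subsequence on which one set $U$ and one triple in (5.1) are used, and on which the limits
$$\nu(R)=\lim t^{-1}\log\|R\|\in[-\infty,\operatorname{wt}R]$$
exist. We have $\nu(x')=0$ and $\nu(Q)\ge0$. Extend $\nu$ additively to products and quotients.

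If $\nu(R)$ is finite, take $A>-\nu(R)$. Then $\|R\|e^{At}\to\infty$, and (5.6) yields $\partial\log\|R\|/\partial t\to\nu(R)$. Put $Z=2t_x\ne0$, where $t_x$ is the derivative of $t$ with respect to $x$ along the germ. If $F$ is a weight-zero Laurent monomial in listed differentials with finite $\nu$, we obtain
$$dF/dx=(\nu(F)+o(1))\,ZF.\tag{5.7}$$

**Step 4: the germs are asymptotically monomial.** Put $a=\nu(w_1)$. From $v\ge\eta t$, (5.1) and $h\ge C^{-1}n_0$,
$$a\ge\eta+\limsup t^{-1}\log(h/n_0)\ge\eta.\tag{5.8}$$

Apply (5.7) to $w+2$, which has $\nu=0$. This gives $w_1=o(Z)$. Applying it to $w_1$ gives $w_2=(a+o(1))Zw_1$. Hence $t^{-1}\log|Z|$ tends to $b=\nu(w_2)-a$, and
$$0<a\le b\le A_0.$$
By induction, for $j<Nd_0$,
$$\nu(w_j)=a+(j-1)b,\qquad w_{j+1}=(a+(j-1)b+o(1))Zw_j.$$

On each germ, put $\tilde x=Z(x-x(0))$ and $\tilde w=(Z/w_1)(w-w(0))$, with $Z$ and $w_1$ evaluated at the base point. The derivatives of $\tilde w(\tilde x)$ at $0$, up to order $Nd_0$, converge to those of a primitive of $(1-b\tilde x)^{-a/b}$. Put $s=1-b\tilde x$ and $\epsilon=1-a/b\in[0,1)$. This primitive is a nonconstant affine function of $s^\epsilon$ if $\epsilon>0$, and of $\log s$ if $\epsilon=0$.

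Let $d=\min(d_0,\lceil1/\epsilon\rceil)$, with $d=d_0$ if $\epsilon=0$. Then
$$d\ge2,\qquad (d-1)\epsilon<1,\qquad b(1-1/d)\ge a-\eta/4.$$
For $i<N$ and $j<d$, the functions $s^{i+j\epsilon}$, respectively $s^i(\log s)^j$, form a fundamental system of an Euler differential equation. Their Wronskian at $s=1$ is nonzero. Hence $\operatorname{Wr}_{\tilde x}(\tilde x^i\tilde w^j)(0)$ has a nonzero limit.

Translations of $x$ and $w$ act unipotently on the monomials $x^iw^j$. Thus
$$\operatorname{Wr}_x(x^iw^j)=Z^{M(N-1)(d-1)/2}\,w_1^{M(d-1)/2}\operatorname{Wr}_{\tilde x}(\tilde x^i\tilde w^j).$$
Since $\nu(Q)\ge0$ and $a>0$, inequality (5.2) gives
$$\frac{\nu(W_d)}{m_d}\ge b\Big(1-\frac1d\Big)-\frac\eta4\ge a-\frac\eta2.$$
But $h\ge C^{-1}|W_d|^{1/m_d}$, so this contradicts (5.8). ∎

## 6. A Gauss–Bonnet inequality

The irreducible germs of analytic curves tangent to $V$ form a Hausdorff complex manifold of dimension one, with charts given by local normalizations. We call its connected components *leaves*. Each leaf maps to $X$, every nonconstant curve lifts to a leaf, and $\Omega^{\rm an}$ is the set of smooth germs. Cusps are thus interior points of leaves. The operators $\partial$ and $\Delta$ apply to any function on $\Omega^{\rm an}$ that is smooth along leaves.

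For $c\in\mathbb R$ and a curve $f$, consider the equation
$$(\log\rho)_{\zeta\bar\zeta}=\rho^2+c|f'|^2\tag{6.1}$$
for a conformal metric $\rho|d\zeta|$. A *subsolution* satisfies $\ge$. Call $c$ *feasible* if the universal cover of every leaf carries a smooth positive subsolution.

**Proposition 6.1.** *If $c$ is feasible, every harmonic measure satisfies $K_\infty\ge c$.*

Apply Lemma 4.1 to the directed manifold $(X_l,V_l)$, whose tower is $(X_k)_{k\ge l}$. By restriction we obtain functions $\Psi_k^l$ on $X_k^{\rm reg}$, for $k\ge l+2$. They are nondecreasing in $k$, their limit is finite on $\Omega^{\rm an}$, and by (2.2) for $(X_l,V_l)$,
$$\Delta\Psi_k^l\ge-C_lq_{l+1},\qquad \Psi_k^l\le3\log(n_{k-1}/n_l)+C_{k,l}.\tag{6.2}$$
It is essential that the coefficient $3$ does not depend on $l$.

**Lemma 6.2.** *If $c$ is feasible, there is a Borel function $v$ on $\Omega^{\rm an}$, smooth along leaves, such that*
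$$\kappa_{n_0}+\Delta v=e^{2v}+c,\qquad v\le\Psi_\infty^l+\log(n_l/n_0)+C_l\quad\text{for every }l\ge0.$$

*Proof.* A *test curve* is either a curve holomorphic near $\overline{\mathbb D}$, or a map $f:\mathbb P^1\to X$ with $-c\int f^*\omega>2$. The method of sub- and supersolutions gives a solution $\rho_f$ of (6.1) on each test curve, as follows.

* On the disc, let $U_f$ solve $(U_f)_{\zeta\bar\zeta}=c|f'|^2$ with zero boundary values. Use the barriers $\lambda\exp(U_f\pm\|U_f\|_\infty)$.
* On $\mathbb P^1$, the degree condition gives a smooth metric $\rho_0$ with $(\log\rho_0)_{\zeta\bar\zeta}-c|f'|^2>0$. Use a small and a large multiple of $\rho_0$.

Every subsolution $\rho=O(\lambda)$ on the disc, with zeros allowed, is at most $\rho_f$. Indeed, at a maximum of $\log(\rho/\rho_f)-\varepsilon\log\lambda$ we have $\rho^2-\rho_f^2\le\varepsilon\lambda^2\le C\varepsilon\rho_f^2$, and we let $\varepsilon\to0$. The analogous comparison on $\mathbb P^1$ is the ordinary maximum principle.

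The value $\rho_f(0)$ is continuous in $f$ for the $C^1$ topology. On the disc, comparison gives $|\log(\rho_f/\rho_{\tilde f})|\le2\|U_f-U_{\tilde f}\|_\infty$. On $\mathbb P^1$, evaluate the two equations at the extrema of $\rho_f/\rho_{\tilde f}$.

If a leaf is $\mathbb P^1$, integrating its subsolution shows that it is a test curve, and we give it the metric $\rho_f$. For any other leaf, exhaust the universal cover by round discs. The solutions on these discs decrease and dominate every subsolution. By feasibility and interior elliptic estimates, they converge to a smooth positive solution. This solution is maximal, so it descends to the leaf.

On $\Omega^{\rm an}$, write the resulting metric as $e^vn_0$. The equation for $v$ follows from (6.1). Moreover,
$$e^{v(\gamma)}=\inf\{\rho_f(0)/|f'(0)|:\ f\text{ is a test curve},\ f'(0)\ne0,\ f\text{ has germ }\gamma\text{ at }0\}.\tag{6.3}$$
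The inequality $\le$ follows by pulling back the metric of the leaf and applying comparison. The reverse inequality follows from the construction.

Test curves with $f'(0)\neq0$ form a countable union of compact families: bound the derivative on a disc of radius $1+1/j$, or on $\mathbb P^1$, and require $|f'(0)|\ge1/j$. By (6.3), each set $\{v<a\}$ is $\sigma$-compact. So $v$ is Borel.

Finally, apply Lemma 4.1(c) to the lift of $\gamma$ to $X_l$, and project the resulting disc to $X$. We obtain a test curve with $|f'|\le C_l$ and $|f'(0)|\ge C_l^{-1}e^{-\Psi^l_\infty}n_0/n_l$. The upper barrier bounds $\rho_f(0)$ by a constant depending only on $l$ and $c$. Now (6.3) gives the stated bound. ∎

Harmonicity concerns only functions of finitely many derivatives, so we need an approximation lemma.

For $\gamma\in G_R$ over $\operatorname{supp}\chi_\alpha$, let $S_{\alpha,s}\gamma$ be the germ of the same curve at the point where $x_\alpha$ has increased by $s$. By (4.2) and Cauchy's inequalities, for $|s|\le\delta_R$ this germ is defined, is continuous in $(\gamma,s)$, and lies in a fixed $G_{R'}$.

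**Lemma 6.3.** *Let $u\ge-A$ be Borel on $\Omega^{\rm an}$ and smooth along leaves. Suppose that $u$, $|\partial u|$ and $\Delta u$ are bounded on each $G_R$, and that $u\le w$ with $w$ lower semicontinuous. Given $R$ and $\varepsilon>0$, there is a smooth function $\tilde u$ on some $X_j^{\rm reg}$ such that*
$$-A-1\le\tilde u\le w+2\ \text{ on }G_R,\qquad\int_{G_R}|\Delta\tilde u-\Delta u|\,d\mu<\varepsilon.$$

*Proof.* Let $\phi_\delta$ be a smooth probability density supported in $|s|<\delta$, with $\delta$ much smaller than $\delta_R$. Put
$$\mathcal MF(\gamma)=\sum_\alpha\chi_\alpha^2(\gamma)\int F(S_{\alpha,s}\gamma)\,\phi_\delta(s)\,d^2s.$$
Each integral is an ordinary convolution in the coordinate $x_\alpha$ on the leaf. As $\delta\to0$, we have $\Delta\mathcal Mu\to\Delta u$ pointwise and boundedly on $G_R$. Fix $\delta$ so that the $L^1$ error is less than $\varepsilon/2$, and so that $|u(S_{\alpha,s}\gamma)-u(\gamma)|\le1$ for $\gamma\in G_R$ and $|s|\le\delta$.

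Let $\mathcal K$ be the compact set of these shifted germs. Let $\mu'$ be the sum over $\alpha$ of the images of $\mu|_{G_R}\otimes d^2s$ under the shifts, restricted to $\operatorname{supp}\chi_\alpha$ and $|s|\le\delta$. Putting the derivatives on $\phi_\delta$ and $\chi_\alpha$ gives
$$\int_{G_R}|\Delta\mathcal MF|\,d\mu\le C\|F\|_{L^1(\mu')}.$$

By compactness, the function
$$w^\flat(\gamma')=\min\{w(\gamma):S_{\alpha,s}\gamma=\gamma'\},$$
with the minimum taken over these same shifts, is lower semicontinuous on $\mathcal K$. It satisfies $u\le w^\flat+1$.

Approximate $u$, boundedly and $\mu'$-almost everywhere, by continuous functions $\ge-A$. Take their minima with continuous functions $\ge-A$ increasing to $w^\flat+1$. Then apply Stone–Weierstrass. This produces a smooth function $F$ of a finite jet, arbitrarily close to $u$ in $L^1(\mu')$, with
$$-A-\tfrac12\le F\le w^\flat+\tfrac32\quad\text{on }\mathcal K.$$
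Thus $\mathcal MF$ satisfies the required inequalities with room to spare.

The coordinates of any fixed jet of $S_{\alpha,s}\gamma$ are given by the series $\sum a_is^i$ and finitely many of its derivatives. In the formula for $\mathcal MF$, replace this series by a long partial sum. To make the result defined everywhere, extend $F$ in each chart from a neighbourhood of the relevant compact set to the whole coordinate space. We obtain a smooth function $\tilde u$ of a finite jet.

The partial sums converge uniformly on discs of a fixed size in the leaves through $G_R$. They are holomorphic along leaves, so their derivatives converge too. Hence $\tilde u\to\mathcal MF$ and $\Delta\tilde u\to\Delta\mathcal MF$ uniformly on $G_R$. ∎

*Proof of Proposition 6.1.* Assume $K_\infty<\infty$, so that Corollary 4.2 applies. Take $v$ from Lemma 6.2. On each $G_R$, it is bounded above and $\Delta v$ is bounded. Harnack's gradient estimate on discs in the leaves gives $|\partial v|\le C_R(1+|v|)$ on $G_R$.

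For $A>0$, put $u=\frac12\log(e^{2v}+e^{-2A})$. Then $u\ge-A$, the functions $u$, $|\partial u|$ and $\Delta u$ are bounded on each $G_R$, and
$$\Delta u\ge\varphi_A:=\frac{e^{2v}}{e^{2v}+e^{-2A}}\,(c-\kappa_{n_0})\in L^1(\mu).$$

Fix $l$ and $\varepsilon>0$. Put
$$w_k=\Psi_k^l+\log(n_l/n_0)+C,\qquad t_k=w_k+3+\varepsilon\Psi_k,$$
with $C$ chosen so that $u\le w_\infty$. By (6.2), there is $g\in L^1(\mu)$ such that $\varphi_A+g\ge0$ and $\Delta t_k+g\ge0$ for all $k$. By (6.2) and Lemma 3.1,
$$\Phi(t_k)\le D:=3(K_\infty-K_l)+K_l-K_0+\varepsilon B.$$

Apply Lemma 6.3 on $G_{R+1}$, with $w=w_\infty$. For large $k$ we have
$$\tilde u<w_k+3\quad\text{on }\{\Psi_k\le R+1\}.$$
Otherwise, monotonicity in $k$ and a diagonal subsequence would give a point of $G_{R+1}$ with $\tilde u\ge w_\infty+3$.

Choose a smooth convex $\Gamma$ that vanishes on $(-\infty,0]$ and has $\Gamma'=1$ on $[1,\infty)$. On $\{\Psi_k<R+1\}$, the function $\Gamma(\tilde u-t_k+\varepsilon R)$ vanishes wherever $\Psi_k\ge R$. It therefore extends by zero to a test function.

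Let $p_k=\Gamma'(\tilde u-t_k+\varepsilon R)$, also extended by zero. Harmonicity and convexity give $\int p_k(\Delta\tilde u-\Delta t_k)\,d\mu\le0$. Hence
$$\int p_k(\Delta\tilde u+g)\,d\mu\le\int p_k(\Delta t_k+g)\,d\mu\le D+\int g\,d\mu.$$
For large $k$, the function $\Delta\tilde u$ is bounded on the support of $p_k$, uniformly in $k$. The $p_k$ decrease to a function supported in $G_{R+1}$ and equal to $1$ on
$$Y_R=G_R\cap\{t_\infty\le\varepsilon R-A-2\}.$$
Letting $k\to\infty$ and replacing $\Delta\tilde u$ by $\Delta u$, we obtain
$$\int_{Y_R}(\varphi_A+g)\,d\mu\le D+\varepsilon+\int g\,d\mu.$$

The sets $Y_R$ exhaust $\Omega^{\rm an}$, so $\int\varphi_A\,d\mu\le D+\varepsilon$. Letting $\varepsilon\to0$ and then $l\to\infty$ gives $\int\varphi_A\,d\mu\le K_\infty-K_0$. As $A\to\infty$, the left side tends to $c-K_0$. ∎

## 7. Proofs of Theorems A and B

Propositions 3.3, 5.1 and 6.1 together give
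$$J\ge c\quad\text{for every feasible }c.\tag{7.1}$$

If $c<J$, take an admissible $h_0$ with $\inf\kappa_{h_0}>c$. Let $k$ be at least its order. By (2.1), for small $s>0$ the metric $h=h_0^{1-s}H_k^s$ satisfies
$$\kappa_h\ge c+\varepsilon q_k,\quad\text{that is,}\quad\Theta_h\ge c\,\omega+\varepsilon\omega_k\ \text{ along }V_k,\tag{7.2}$$
for some $\varepsilon>0$.

If $c\ge0$, then (2.3) and the Ahlfors–Schwarz lemma give $h(f)\le C\lambda$ for all discs $f$. This excludes nonconstant entire curves, as in Demailly's argument. So $J>0$ implies hyperbolicity.

### The hyperbolic case

By Brody's lemma, $|f'|\le C\lambda$ for all discs. Hence $E(r)\le C^2$. Fix $r\in(0,1)$ and $0<c<1/E(r)$. We show that $c$ is feasible.

Every leaf is covered by a disc $f:\mathbb D\to X$. Consider the radial probability measure
$$d\nu_r=\frac{\log^+(r/|\zeta|)}{-\log(1-r^2)}\,\lambda^2\,\frac i\pi\, d\zeta\wedge d\bar\zeta.$$
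Put $\mathcal AF(a)=\int F\circ\phi_a\,d\nu_r$, where $\phi_a\in\operatorname{Aut}\mathbb D$ sends $0$ to $a$. This radial averaging operator commutes with the invariant Laplacian.

Solve $U_{\zeta\bar\zeta}=|f'|^2$ on $\mathbb D$. Then $U\le\mathcal AU$ by subharmonicity, and
$$\big(\lambda^{-2}(\mathcal AU)_{\zeta\bar\zeta}\big)(a)=\frac{T_{f\circ\phi_a}(r)}{-\log(1-r^2)}\le E(r).$$
Therefore
$$\rho=(1-cE(r))^{1/2}\,\lambda\,e^{c(U-\mathcal AU)}$$
is a subsolution of (6.1). By (7.1),
$$J\ge1/\inf_rE(r)>0.\tag{7.3}$$
Now (7.2) provides the required metric for all large $k$. The converse is [D, Theorem 7.8]. **This proves Theorem A.**

To compute $J$, let $0<c<J$ and take $h$ as in (7.2). The family of discs is compact and invariant under $\operatorname{Aut}\mathbb D$. So at points where $c|f'|^2\ge\lambda^2$, the $k$-jet of $f$ lies in a fixed compact subset of $X_k^{\rm reg}$. At such points $h(f)\ge2b\lambda$, with $b>0$ independent of $f$.

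Put $\psi=\log\max(h(f),b\lambda)$. Near the points just considered, $\psi=\log h(f)$. Near all other points, both $\log h(f)$ and $\log(b\lambda)$ have $\zeta\bar\zeta$-derivative at least $c|f'|^2$. Thus $\psi_{\zeta\bar\zeta}\ge c|f'|^2$ on $\mathbb D$, and $|\psi-\log\lambda|\le C$. Jensen's formula gives, uniformly in $f$,
$$cT_f(r)\le-\log(1-r^2)+C.$$
Hence $\limsup_{r\to1}E(r)\le1/J$. Together with (7.3), this proves B(3).

### The nonhyperbolic case

We already know that $J\le0$. If $f:\mathbb P^1\to X$ is nonconstant and $c<J$, integrating (2.3) gives $-2\ge c\int f^*\omega$. Thus $J\le-2/a_{\min}$, where we put $a_{\min}=\infty$ if there is no rational curve. Since $J>-\infty$, we have $a_{\min}>0$.

Let $c<-2/a_{\min}$, and let $f:S\to X$ be the universal cover of a leaf. If $S=\mathbb D$, then $\lambda$ is a subsolution.

Otherwise $S$ is $\mathbb P^1$ or $\mathbb C$, and $-c\int_Sf^*\omega>2$. For $\mathbb P^1$ this follows from the choice of $c$. For $\mathbb C$ the area is infinite. Indeed, if it were finite, Bishop's extension theorem applied to the graph would extend $f$ to $\mathbb P^1$, and the leaf would be rational.

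Choose a smooth cutoff $0\le\chi\le1$, compactly supported in $S$, with $-c\int\chi f^*\omega>2$. There is a smooth metric $\rho_0$ on $\mathbb P^1$ with $(\log\rho_0)_{\zeta\bar\zeta}-c\chi|f'|^2>0$. Since $c<0$, a small multiple of $\rho_0$ is a subsolution on $S$.

So $c$ is feasible, and (7.1) proves B(1) and B(2). ∎

## 8. Proof of Theorem C

**The lower bound.** Let $c<J$, and take $h$ as in (7.2). Let $T$ be a current occurring in the definition of $\operatorname{hyp}^{(k)}_*$. Since $T$ is positive and directed, $\Theta_h\wedge T\ge c\,\omega\wedge T$ on $X_k^{\rm reg}$.

The function $u=\log(n_{k-1}/h)$ is bounded below, and $dd^cu=\Theta_k-\Theta_h$ on $X_k^{\rm reg}$. The proof of Lemma 3.1 applies with $dd^cu\wedge T$ in place of $\Delta u\,d\mu$. It gives
$$0\le\int_{X_k^{\rm reg}}(\Theta_k-\Theta_h)\wedge T\le\langle T,\Theta_k\rangle-c.$$
Hence $\operatorname{hyp}^{(\infty)}\ge\operatorname{hyp}_*^{(\infty)}\ge J$.

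**The upper bound for $dd^c$-closed currents.** A harmonic measure defines currents $T_k$ on $X_k$ by
$$\langle T_k,\alpha\rangle=\int\frac{\alpha(f'_{[k]})}{|f'|^2}\,d\mu.\tag{8.1}$$
They are positive, directed by $V_k$, and carried by $X_k^{\rm reg}$. They are $dd^c$-closed, by Lemma 3.1 applied to $\pm u$ for $u\in C^\infty(X_k)$. Also $\langle T_k,\omega\rangle=1$ and $\langle T_k,\Theta_k\rangle=K_{k-1}$. If $J<\infty$, Propositions 3.3 and 5.1 now give $\operatorname{hyp}_*^{(k)}\le J$ for all $k$.

**The upper bound for closed currents.** Let $f$ be a rational curve. Its derivative $f'_{[k-1]}$ is a nonzero morphism $T_{\mathbb P^1}\to f_{[k]}^*\mathcal O_{X_k}(-1)$, so $\int f_{[k]}^*\Theta_k\le-2$. This gives $\operatorname{hyp}^{(k)}\le-2/a_{\min}=J$ when $X$ has a rational curve.

It remains to show that $\operatorname{hyp}^{(k)}\le0$ whenever $X$ is not hyperbolic. Take a Brody curve $f:\mathbb C\to X$ with $|f'|\le1$ and $f'(0)\ne0$.

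For $0<s\le1$, the metric $h=h_{j,m}^{1-s}H_j^s$ satisfies $\kappa_h\ge\varepsilon q_j-A$ for some $\varepsilon,A>0$. By (2.3), the Ahlfors–Schwarz lemma applies to $e^{A|\zeta-\zeta_0|^2}h(f)$ on the unit disc about any $\zeta_0$. So $h(f)$ is bounded on $\mathbb C$. By Jensen's formula,
$$\int\log^+(r/|\zeta|)\big((1-s)\kappa_{h_{j,m}}+s\kappa_{H_j}\big)f^*\omega\le C\qquad\text{for all }r.\tag{8.2}$$
Taking $s=1$ shows that the characteristic function of each $f_{[j]}$ is $O(T_f(r))$.

Fix $k$. By Ahlfors' length–area lemma (see [DNV, Lemma 2.2 and §2.3]), there are $r_n\to\infty$ such that every limit of the currents
$$T_f(r_n)^{-1}(f_{[k+1]})_*\log^+(r_n/|\zeta|)$$
is closed. Let $S$ be their limit along a nonprincipal ultrafilter. Along the same ultrafilter, define
$$\Lambda(\varphi)=\lim T_f(r_n)^{-1}\int\log^+(r_n/|\zeta|)\,\varphi\,f^*\omega,\qquad\varphi\in\mathcal E.$$

Jensen's formula gives $\Lambda(\Delta u)=0$ for test functions. Letting $s\to0$ after taking the limit in (8.2) gives $\Lambda(\varphi)\le0$ whenever $\varphi\le\kappa_{h_{j,m}}$. By Lemma 3.2 and Proposition 5.1, we obtain a harmonic measure with $K_\infty\le0$.

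This measure agrees with $\Lambda$ on $C_c(X_{k+1}^{\rm reg})$. Its current (8.1) is therefore the pushforward to $X_k$ of $\mathbf 1_{X_{k+1}^{\rm reg}}S$, which is closed by the Skoda–El Mir theorem. Hence $\operatorname{hyp}^{(k)}\le K_{k-1}\le0$.

The last assertions of Theorem C follow from Theorem B. ∎
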